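\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}{Question}

\def\lra{\longrightarrow}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cD{\mathcal D}
\def\fM{\mathfrak M}
\def\area{\textnormal{area}}
\def\ev{\textnormal{ev}}
\def\id{\textnormal{id}}
\def\p{\partial}

\title{Complex Lines Through Prescribed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every tame almost complex structure on $X\times T^2$ admits a complex line, where $X$ is an arbitrary closed symplectic manifold. This removes all the hypotheses from theorems of Cattalani and of Fuchs and Yang. The same holds for every symplectic fibration over $T^2$. If $X$ is symplectically aspherical, we show that a complex line passes through every point of $X\times T^2$, and we obtain the same conclusion for nilmanifolds with invariant symplectic forms. Finally, we show that the Kobayashi pseudodistance of a torus vanishes identically for every almost complex structure tamed by a linear symplectic form.
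\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textit{complex line} in an almost complex manifold $(M,J)$ is a nonconstant $J$-holomorphic map $\C\lra M$. A symplectic form can force complex lines to exist even when it does not force any closed curves. The first instance is due to Bangert~\cite{Ban98}, who found a complex line for each almost complex structure tamed by the standard form on $T^{2n}$. Gromov~\cite{Gro00} proposed a systematic study of this phenomenon, and noncompact versions appear in \cite{Bio04,LW15}. For products, the best result so far is the following.

\begin{thm}[\cite{Cat25,FY26}]\label{known_thm}
Let $(X,\omega_X)$ be a closed symplectic manifold containing a closed Lagrangian $L_X$ such that $\omega_X$ vanishes on $\pi_2(X,L_X)$. Then every almost complex structure on $X\times T^2$ tamed by $\omega_X\oplus\omega_{std}$ admits a complex line.
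\end{thm}

Cattalani~\cite[Theorem~1.4]{Cat25} proved this when $X$ is symplectically aspherical, retracts onto $L_X$, and has at most quadratic homological Dehn function. The version above is due to Fuchs and Yang~\cite{FY26}. Nguyen~\cite{Ngu26} adapted the method to four-dimensional surface bundles over $T^2$ with a compatible symplectic pair, including the Kodaira-Thurston manifold. Liu, Yang, and You~\cite[Theorem~D]{LYY26} used an isoperimetric inequality for genus zero curves to treat all nilmanifolds with invariant forms. Each of these theorems produces one complex line and does not say where it is. We remove the assumptions on $X$ and also locate the lines.

\begin{dfn}
The \textit{Kobayashi pseudodistance} $d_J$ of $(M,J)$ is the largest pseudodistance on $M$ for which every $J$-holomorphic map from the Poincar\'e disk is $1$-Lipschitz.
\end{dfn}

Any two points of a complex line are at $d_J$-distance zero. We call a closed $2$-form \textit{aspherical} if it integrates to zero over every sphere.

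\begin{thm}\label{product_thm}
Let $(X,\omega_X)$ be any closed connected symplectic manifold and $J$ be an almost complex structure on $X\times T^2$ tamed by $\omega_X\oplus\omega_{std}$.
\begin{enumerate}[label=(\alph*)]
\item There is a complex line in $(X\times T^2,J)$.
\item Every point is at $d_J$-distance zero from a complex line.
\item If $\omega_X$ is aspherical, every point lies on a complex line with bounded derivative.
\end{enumerate}
\end{thm}

The hypothesis of Theorem~\ref{known_thm} implies that $\omega_X$ is aspherical, so part (c) applies whenever that theorem does. Parts (a) and (b) also cover simply connected $X$, such as K3 surfaces. As far as we know, parts (b) and (c) are new even for $T^{2n}$.\\

Theorem~\ref{product_thm} is a consequence of two more general statements, which exploit different features of the torus factor. The first uses the projection to $T^2$.

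\begin{thm}\label{fibration_thm}
Let $(M,\omega)$ be a closed connected symplectic manifold admitting a submersion $\pi:M\lra T^2$ whose fibers are symplectic. Then every almost complex structure tamed by $\omega$ admits a complex line.
\end{thm}

Nothing is assumed about the fiber, the monodromy, or the curvature of the symplectic connection. Thus Theorem~\ref{fibration_thm} contains both Theorem~\ref{known_thm} and the main theorem of \cite{Ngu26}. Branching cannot be allowed, since a surface of genus $2$ is a branched cover of $T^2$. The proof is in Section~\ref{fibration_sec}. It is short and uses neither Lagrangians nor virtual techniques.\\

The second statement uses the translations of $T^2$. Let $Z:=\C/i\Z$, with coordinate $s+it$, and $Z_{a,b}:=\{a\le s\le b\}\subset Z$. We say that a map from $Z$ or $Z_{a,b}$ to $M$ is \textit{in the class} $\gamma$ if its restrictions to the circles $\{s=\textnormal{const}\}$ lie in the free homotopy class $\gamma$. If $\gamma$ is nontrivial, a $J$-holomorphic map $Z\lra M$ in the class $\gamma$ lifts to a complex line.

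\begin{dfn}
An \textit{Ahlfors current} is a weak limit of currents $D_k/\area(D_k)$, where $D_k$ are $J$-holomorphic disks with $\textnormal{length}(\p D_k)/\area(D_k)\to0$; see \cite[Definition~1.2]{Cat25}. We call it \textit{spherical} if it vanishes on every aspherical closed $2$-form.
\end{dfn}

A rational curve, divided by its area, is a spherical Ahlfors current. If $J$ is tamed by an aspherical form $\omega$, there are no spherical Ahlfors currents, because every Ahlfors current is positive on $\omega$.

\begin{thm}\label{loop_thm}
Let $(M,\omega)$ be a closed connected symplectic manifold and $(\phi_t)_{t\in\R/\Z}$ be a smooth loop of symplectomorphisms with $\phi_0=\id$. Suppose the free homotopy class $\gamma$ of the orbits $t\mapsto\phi_t(x)$ is nontrivial. Let $J$ be tamed by $\omega$.
\begin{enumerate}[label=(\alph*)]
\item There are a $J$-holomorphic map $u:Z\lra M$ in the class $\gamma$ and $C>0$ such that $\area(u|_{Z_{-r,r}})\le Cr$ for all $r>0$.
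\item Every point of $M$ is at $d_J$-distance zero from a complex line.
\item If $J$ has no spherical Ahlfors current, and in particular if $\omega$ is aspherical, then every point of $M$ lies on a $J$-holomorphic map $u:Z\lra M$ in the class $\gamma$ with bounded derivative.
\end{enumerate}
\end{thm}

In particular, every nonzero element of $\pi_1(T^2)$ is represented by a $J$-holomorphic cylinder in $X\times T^2$. Cylinders cannot be replaced by closed curves, as a generic complex torus of dimension at least $2$ contains none. The next corollary strengthens the answer given in \cite{Ngu26,LYY26} to \cite[Question~1]{Cat25}.

\begin{crl}\label{nil_crl}
Let $N=\Gamma\backslash G$ be a closed nilmanifold of positive dimension with a symplectic form $\omega_N$ that lifts to a left-invariant form on $G$. For every $J$ tamed by $\omega_N$, every point of $N$ lies on a complex line with bounded derivative. Moreover, Theorem~\ref{product_thm} holds with $(N,\omega_N)$ in place of $(T^2,\omega_{std})$.
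\end{crl}

Theorems~\ref{loop_thm} and \ref{product_thm} and Corollary~\ref{nil_crl} are proved in Section~\ref{cylinder_sec}. Undoing the loop $\phi_t$ turns a long cylinder in the class $\gamma$ into part of a null-homologous sphere that solves an inhomogeneous Cauchy-Riemann equation. Such spheres exist through every point, and the resulting cylinders have area linear in their length. The main issue is to keep this area from concentrating near the chosen point. We show that any such concentration produces a spherical Ahlfors current. These currents thus play the role that sphere bubbles play for closed curves, in line with the analogy developed in \cite{Cat25}. When they are present, we obtain only parts (a) and (b), and we have not been able to settle the following.

\begin{ques}
Does Theorem~\ref{product_thm}(c) hold without the asphericity assumption, if the derivative is not required to be bounded?
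\end{ques}

Our last theorem, proved in Section~\ref{chain_sec}, shows that these cylinders are numerous enough to connect points.

\begin{thm}\label{chain_thm}
Let $(X,\omega_X)$ be a closed connected symplectically aspherical manifold, possibly a point, and $\omega_{lin}$ be a linear symplectic form on $T^{2n}$. Let $J$ be tamed by $\omega_X\oplus\omega_{lin}$. Then every point of $X\times T^{2n}$ is joined to every fiber $X\times\{y\}$ by a chain of $2n$ complex lines with bounded derivative. In particular, $d_J$ vanishes identically on $T^{2n}$ for every $J$ tamed by $\omega_{lin}$.
\end{thm}

\begin{ques}
Does $d_J$ vanish identically in the setting of the first claim of Corollary~\ref{nil_crl}?
\end{ques}

Several of our tools are classical. The inhomogeneous equation and its reformulation in terms of graphs are due to Gromov~\cite{Gro85}. Floer's equation for non-Hamiltonian symplectic vector fields was studied by L\^e and Ono~\cite{LO95}, and the change of variables by a loop is that of Seidel~\cite{Sei97}. The use of \v Cech cohomology of spaces of solutions goes back to Hofer~\cite{Hof88} and Floer~\cite{Flo89}.

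\section{Perturbed spheres}\label{sphere_sec}

This section collects the existence result behind all of our theorems (Proposition~\ref{existence_prp}) and two standard facts about disks. From now on, $(M,\omega)$ is a closed connected symplectic manifold and $J$ is a smooth almost complex structure tamed by $\omega$. We use the $J$-invariant metric with $|\xi|^2=\omega(\xi,J\xi)$. If $u$ is $J$-holomorphic and $s+it$ is a conformal coordinate, then
$$|du|=|\p_su|=|\p_tu|\quad\textnormal{and}\quad\area(u)=\int u^*\omega=\int|\p_su|^2\,ds\,dt.$$
We write $\D$ for the open unit disk and $j$ for the complex structure of $S^2$.

\subsection{The inhomogeneous equation}

A \textit{datum} $\cD$ consists of a smooth family $(J_z)_{z\in S^2}$ of almost complex structures tamed by $\omega$ and a smooth $1$-form $\nu$ on $S^2$ with values in vector fields on $M$. A \textit{solution} of $\cD$ is a smooth map $v:S^2\lra M$ such that
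\begin{equation}\label{inhom_eq}
(dv-\nu)\circ j=J_z\circ(dv-\nu),
\end{equation}
where $\nu$ and $J_z$ are evaluated at $(z,v(z))$. We denote by $\fM(\cD)$ the space of null-homologous solutions, with the $C^\infty$ topology, and by $\ev_z:\fM(\cD)\lra M$ the evaluation at $z$.

\begin{thm}[{\cite[Sections~5 and 9]{Par16}; see also \cite{HS22}}]\label{vfc_thm}
Let $W$ be a closed symplectic manifold, $A\in H_2(W;\Z)$, and $I$ be a tame almost complex structure. The compact space $\overline{\fM}_{0,1}(A;I)$ of stable genus zero $I$-holomorphic maps in the class $A$ with one marked point carries a virtual fundamental class, which is a linear functional on its rational \v Cech cohomology. The pushforward of this class under the evaluation map to $W$ is independent of $I$. If all elements of the space have smooth domain, are regular, and have no automorphisms, it is the usual fundamental class.
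\end{thm}

\begin{prp}\label{existence_prp}
Let $\cD$ be a datum and $\mu$ be the generator of the top cohomology of $M$.
\begin{enumerate}[label=(\arabic*)]
\item For all $z_0\in S^2$ and $p\in M$, there is a solution $v$ with $\int v^*\omega\le0$ such that $v(z_0)$ equals $p$ or is joined to $p$ by a chain of $J_{z_0}$-holomorphic spheres.
\item If no $J_z$ admits a rational curve, then $\fM(\cD)$ is compact and $\ev_z^*\mu\neq0$ in $\check H^*(\fM(\cD);\Q)$ for every $z\in S^2$. In particular, $\fM(\cD)$ is nonempty.
\end{enumerate}
\end{prp}

\begin{proof}
Define an almost complex structure on $W:=S^2\times M$ by
$$I(\zeta,\xi):=\big(j\zeta,\,J_z(\xi-\nu(\zeta))+\nu(j\zeta)\big).$$
The projection to $S^2$ is holomorphic, $I$ restricts to $J_z$ on the fiber over $z$, and the graph of $v$ is $I$-holomorphic if and only if (\ref{inhom_eq}) holds. Let $\sigma$ be a positive area form on $S^2$ of total area $1$. For large $K$, the form $K\sigma\oplus\omega$ tames $I$. It also tames $j\oplus J$.

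Let $A:=[S^2\times\textnormal{pt}]$. For $j\oplus J$, the stable maps in the class $A$ are the spheres $S^2\times\{x\}$, since their projections to $M$ have zero area. They are regular, and the evaluation map identifies $\overline{\fM}_{0,1}(A;j\oplus J)$ with $W$. By Theorem~\ref{vfc_thm},
\begin{equation}\label{degree_eq}
\ev^*([\sigma]\times\mu)\neq0\quad\textnormal{in }\check H^*\big(\overline{\fM}_{0,1}(A;I);\Q\big).
\end{equation}
A stable $I$-holomorphic map in the class $A$ has degree $1$ over $S^2$. Hence exactly one of its components is the graph of a solution $v$, and the others lie in fibers. The $\omega$-areas of all components add up to $0$, so $\int v^*\omega\le0$.

The class $[\sigma]\times\mu$ vanishes on the complement of any point of $W$. By (\ref{degree_eq}), some stable map thus passes through $(z_0,p)$. As its domain is connected, (1) follows.

Under the assumption of (2), the components in the fibers are constant, so by stability there are none. Therefore $\overline{\fM}_{0,1}(A;I)=S^2\times\fM(\cD)$, with $\ev(z,v)=(z,v(z))$. By the K\"unneth formula and $[\sigma]^2=0$, the class in (\ref{degree_eq}) is $[\sigma]\times\ev_z^*\mu$. This gives (2).
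\end{proof}

\begin{rmk}
Suppose $\omega$ is aspherical, or $J_z=J$ for all $z$ and $J$ has no rational curves. Then $\cD$ is joined to the datum $(J,0)$ through data without rational curves, and only graphs occur along the way. In this case Theorem~\ref{vfc_thm} can be replaced by the classical cobordism argument with generic $\nu$, as in \cite{Gro85,McD12}, and the continuity of \v Cech cohomology. This suffices for Theorem~\ref{product_thm}(a),(c), for Theorems~\ref{fibration_thm} and \ref{chain_thm}, and for the aspherical case of Theorem~\ref{loop_thm}.
\end{rmk}

\subsection{Disks}

\begin{lmm}[{Brody's lemma \cite{Bro78,Duv17}}]\label{brody_lmm}
Let $u_k:\D\lra M$ be $J$-holomorphic maps with $|du_k(0)|\to\infty$. After passing to a subsequence, there is a complex line each point of which is a limit of points in $u_k(\D)$. In particular, if there is no complex line, then there is $C>0$ such that
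$$|du(\zeta)|\le C/(1-|\zeta|)$$
for all $J$-holomorphic $u:\D\lra M$ and $\zeta\in\D$.
\end{lmm}

The next fact is also well known. We include its proof for convenience.

\begin{lmm}\label{continuity_lmm}
The pseudodistance $d_J$ is continuous.
\end{lmm}

\begin{proof}
Fix $x\in M$, $\varepsilon\in(0,1)$, $q>2$, and a chart around $x$ in which $J(x)=i$. The map $u\mapsto\p_su+J(u)\p_tu$ from $W^{1,q}(\D)$ to $L^q(\D)$ has derivative $\p_s+i\p_t$ at the constant map $x$. This operator is surjective and its kernel contains the complex affine maps. Thus the $J$-holomorphic disks near the constant one form a Banach manifold, and $u\mapsto(u(0),u(\varepsilon))$ is a submersion at the constant disk. It follows that $d_J(x,\cdot)$ is bounded on a neighborhood of $x$ by the Poincar\'e distance from $0$ to $\varepsilon$. The claim now follows from the triangle inequality.
\end{proof}

\section{Fibrations over the torus}\label{fibration_sec}

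Here we prove Theorem~\ref{fibration_thm}. We solve (\ref{inhom_eq}) with a large perturbation supported in one hemisphere. On the other hemisphere the solution is $J$-holomorphic, and in the absence of complex lines it cannot move far there. This forces it to follow a fast flow on the first hemisphere, and so to travel too far for the two halves to match.

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{fibration_thm}}}}]
Let $\theta:=\pi^*dx$ and $\eta:=\pi^*dy$, and define a vector field $V$ by $\omega(\cdot,V)=\theta$. It is nowhere zero and $\omega$-orthogonal to the fibers. As the fibers are symplectic, $V$ is nowhere tangent to them. Since $\theta(V)=0$, the function $\eta(V)$ has no zeros. After multiplying $\eta$ by a constant, we may assume
\begin{equation}\label{bracket_eq}
\eta(V)\ge1.
\end{equation}

Suppose $J$ admits no complex line. Then it admits no rational curve. Let $R\ge2$. Below, $C$ denotes positive constants independent of $R$, and integrals of functions are taken with respect to Lebesgue measure. Write $S^2=\C\cup\{\infty\}$ and $z=s+it$. Choose a smooth function $\chi:\C\lra[0,1]$ which is supported in $\D$ and equals $1$ for $|z|\le1-R^{-2}$. By Proposition~\ref{existence_prp}(2) with $J_z=J$ and $\nu=R\chi\,dt\otimes V$, there is a null-homologous map $u:S^2\lra M$ with
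\begin{equation}\label{floer_eq}
\p_tu=J\p_su+R\chi V(u).
\end{equation}
Thus $\omega(\p_su,\p_tu)=|\p_su|^2+R\chi\,\theta(\p_su)$. Since $\int u^*\omega=0$,
\begin{equation}\label{energy_eq}
E:=\int_\C|\p_su|^2=-R\int_\D\chi\,\theta(\p_su).
\end{equation}
By the Cauchy-Schwarz inequality, $E\le CR\sqrt E$, and so $E\le CR^2$.\\

The map $w(\zeta):=u(1/\zeta)$ is $J$-holomorphic on $\D$ and $\int_\D|dw|^2\le E$. We apply Lemma~\ref{brody_lmm} for $|\zeta|\le1-R^{-2}$ and the Cauchy-Schwarz inequality on the remaining annulus, whose area is at most $2\pi R^{-2}$. This gives
\begin{equation}\label{outer_eq}
\int_\D|dw|\le C\int_0^{1-R^{-2}}\frac{dr}{1-r}+CR^{-1}\sqrt E\le C\log R.
\end{equation}
Fix smooth functions $f_1,f_2$ on $S^2$ which agree with $s,t$ on $\D$. As $\theta$ and $\eta$ are closed, the forms $u^*\theta\wedge df_2$ and $u^*\eta\wedge df_1$ integrate to zero over $S^2$. Their integrals over $S^2-\D$ are bounded by (\ref{outer_eq}). Therefore,
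\begin{equation}\label{inner_eq}
\Big|\int_\D\theta(\p_su)\Big|+\Big|\int_\D\eta(\p_tu)\Big|\le C\log R.
\end{equation}
On $\D$, the function $1-\chi$ is supported in a set of area at most $2\pi R^{-2}$. Hence (\ref{energy_eq}) and (\ref{inner_eq}) improve the energy bound to
$$E\le R\Big|\int_\D\theta(\p_su)\Big|+R\int_\D(1-\chi)\,|\theta(\p_su)|\le CR\log R+C\sqrt E\le CR\log R.$$

Finally, apply $\eta$ to (\ref{floer_eq}) and integrate over $\D$. Since $\int\chi\ge1$, (\ref{bracket_eq}) and (\ref{inner_eq}) yield
$$R\le R\int_\D\chi\,\eta(V)=\int_\D\eta(\p_tu)-\int_\D\eta(J\p_su)\le C\log R+C\sqrt{R\log R}.$$
This is false for large $R$.
\end{proof}

\section{Holomorphic cylinders}\label{cylinder_sec}

We now turn to Theorem~\ref{loop_thm} and its consequences. Lemma~\ref{long_lmm} provides long cylinders of controlled total area. Proposition~\ref{gradient_prp}, the main step, turns this global control into a pointwise bound. The limits are taken in Section~\ref{limit_sec}. Throughout, $\phi_t$ and $\gamma$ are as in Theorem~\ref{loop_thm}.

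\subsection{Long cylinders}

Identify $S^2$ with $Z\cup\{\pm\infty\}$ via $z\mapsto e^{2\pi z}$. Let
$$Y_t:=(d\phi_t)^{-1}\p_t\phi_t.$$
Each $\phi_t^*J$ is tamed by $\omega$. Since the space of tame almost complex structures is contractible, there is a smooth family $J_{\lambda,t}$ of them, for $\lambda\in[0,1]$ and $t\in\R/\Z$, with $J_{0,t}=J$ and $J_{1,t}=\phi_t^*J$. For $L\ge1$, choose a smooth function $\beta:\R\lra[0,1]$ which equals $1$ on $[-L,L]$ and vanishes outside of $[-L-1,L+1]$. Let $\cD_L$ be the datum
$$J_{s+it}:=J_{\beta(s),t},\qquad\nu:=-\beta(s)\,dt\otimes Y_t.$$
It equals $(J,0)$ near $\pm\infty$ and is thus smooth on $S^2$. On $Z$, equation (\ref{inhom_eq}) reads
\begin{equation}\label{cylinder_eq}
\p_tv+\beta(s)Y_t(v)=J_{\beta(s),t}\,\p_sv.
\end{equation}

\begin{lmm}\label{long_lmm}
There is $C_0>0$ with the following property. If $L\ge1$ and $v$ is a solution of $\cD_L$ with $\int v^*\omega\le0$, then
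$$u:Z_{-L,L}\lra M,\qquad u(s,t):=\phi_t\big(v(s,t)\big),$$
is $J$-holomorphic, lies in the class $\gamma$, and has area at most $C_0L$.
\end{lmm}

\begin{proof}
We have $\p_su=d\phi_t(\p_sv)$ and $\p_tu=d\phi_t(\p_tv+Y_t)$. Where $\beta=1$, equation (\ref{cylinder_eq}) thus says that $\p_tu=J\p_su$. Letting $s\to-\infty$ deforms the loop $t\mapsto\phi_t(v(s,t))$ to the orbit of $v(-\infty)$, so $u$ is in the class $\gamma$.

The family $J_{\lambda,t}$ is compact. By (\ref{cylinder_eq}), there are therefore $c,C>0$, independent of $L$, such that
$$\omega(\p_sv,\p_tv)\ge c|\p_sv|^2-C\beta|\p_sv|\ge\frac c2|\p_sv|^2-\frac{C^2}{2c}\beta^2$$
on all of $Z$. Integrating gives $\int_Z|\p_sv|^2\le(C/c)^2(2L+2)$. As $d\phi_t$ is uniformly bounded, the area bound follows.
\end{proof}

We call a $J$-holomorphic map $Z_{-L,L}\lra M$ in the class $\gamma$ with area at most $C_0L$ an \textit{$L$-cylinder}. At the point $0\in Z$, the almost complex structure of $\cD_L$ is $\phi_0^*J=J$. Proposition~\ref{existence_prp}(1) thus gives the following.

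\begin{crl}\label{long_crl}
For all $p\in M$ and $L\ge1$, there is an $L$-cylinder $u$ such that $u(0)$ equals $p$ or is joined to $p$ by a chain of $J$-holomorphic spheres.
\end{crl}

\subsection{Local bounds}

For a $J$-holomorphic map $u:Z_{a,b}\lra M$, let
$$e_u(s):=\int_0^1|du(s,t)|^2\,dt.$$
Then $\area(u)=\int_a^be_u$, and the loop $u(s,\cdot)$ has length at most $\sqrt{e_u(s)}$.

\begin{lmm}\label{period_lmm}
Let $\alpha$ be an aspherical closed $2$-form on $M$. There is a constant $C_\alpha$, and for each $\Lambda>0$ a constant $\Delta_\alpha(\Lambda)$, such that
$$\Big|\int u^*\alpha\Big|\le C_\alpha\sqrt{(b-a)\,\area(u)}+\Delta_\alpha(\Lambda)$$
for every $J$-holomorphic $u:Z_{a,b}\lra M$ in the class $\gamma$ with $e_u(a),e_u(b)\le\Lambda^2$.
\end{lmm}

\begin{proof}
Define $\Phi:\R/\Z\times M\lra M$ by $\Phi(t,x):=\phi_t(x)$. By the K\"unneth formula and $\phi_0=\id$,
$$\Phi^*\alpha=\alpha+\theta\wedge dt+d\kappa$$
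for a closed $1$-form $\theta$ on $M$ and a $1$-form $\kappa$ on $\R/\Z\times M$. Let $v(s,t):=\phi_t^{-1}(u(s,t))$, so that $u=\Phi\circ(t,v)$. By Stokes' theorem,
\begin{equation}\label{period_eq}
\int u^*\alpha=\int v^*\alpha+\int_{Z_{a,b}}\theta(\p_sv)\,ds\,dt+\int_{\p Z_{a,b}}(t,v)^*\kappa.
\end{equation}
Since $|\p_sv|$ is at most a constant times $|\p_su|$, the middle term is bounded by $C_\alpha\sqrt{(b-a)\area(u)}$, with $C_\alpha$ independent of $\Lambda$. The two boundary loops of $v$ have length at most a number $\Lambda'$ depending only on $\Lambda$. This bounds the last term.

It remains to bound the first term in terms of $\Lambda$. As $u$ is in the class $\gamma$, the loops $v(s,\cdot)$ are contractible. Hence $v$ lifts to the universal cover $\widetilde M$. By the Hurewicz theorem, the lift of $\alpha$ has a primitive $\lambda$. Thus $\int v^*\alpha$ is the difference of the integrals of $\lambda$ over two closed loops in $\widetilde M$ of length at most $\Lambda'$. For a deck transformation $\tau$, the form $\tau^*\lambda-\lambda$ is closed and therefore exact. So each of the two loops may be translated separately without changing its integral. We can move both into a compact set depending only on $\Lambda'$, and $\lambda$ is bounded on this set.
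\end{proof}

\begin{prp}\label{gradient_prp}
Suppose $J$ has no spherical Ahlfors current. Then there is $K>0$ such that every $L$-cylinder $u$ with $L\ge4$ satisfies $|du|\le K$ on $Z_{-L/4,L/4}$.
\end{prp}

\begin{proof}
We first show that the area of $u$ on $Z_{s-1,s+1}$ is bounded independently of $L$, $u$, and $s\in[-L/4,L/4]$. Otherwise, there are $L_k$-cylinders $u_k$ and $s_k\in[-L_k/4,L_k/4]$ for which these areas tend to infinity. Write $e_k:=e_{u_k}$ and fix $\Lambda\ge\sqrt{2C_0}$.

Since $\int e_k\le C_0L_k$, each of the intervals $[-L_k,-L_k/2]$ and $[L_k/2,L_k]$ contains a point where $e_k\le\Lambda^2$. We can therefore define $a_k$ as the largest $s\le s_k-1$, and $b_k$ as the smallest $s\ge s_k+1$, with $e_k(s)\le\Lambda^2$. Let $A_k$ be the area of $u_k$ on $Z_{a_k,b_k}$ and $T_k$ be the current of integration over this cylinder, divided by $A_k$. By construction,
\begin{equation}\label{short_eq}
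A_k\to\infty\quad\textnormal{and}\quad b_k-a_k\le2+A_k/\Lambda^2.
\end{equation}

Choose a positive integer $N_k$ larger than the length of $u_k([a_k,b_k]\times\{0\})$. The lift of $u_k$ to the rectangle $[a_k,b_k]\times[0,N_k]\subset\C$ has area $N_kA_k$, boundary length at most $2N_k(\Lambda+1)$, and normalized current $T_k$. Rounding the corners makes it a $J$-holomorphic disk and changes these quantities arbitrarily little. The currents $T_k$ have mass at most $1$, so a subsequence converges weakly, and its limit $T_\Lambda$ is an Ahlfors current. By Lemma~\ref{period_lmm} and (\ref{short_eq}),
$$|T_\Lambda(\alpha)|\le\limsup_{k\to\infty}\frac{C_\alpha\sqrt{(2+A_k/\Lambda^2)A_k}+\Delta_\alpha(\Lambda)}{A_k}=\frac{C_\alpha}{\Lambda}$$
for every aspherical closed $2$-form $\alpha$. The set of Ahlfors currents is weakly compact, by a diagonal argument (see \cite[Theorem~1.13]{Cat25}). Any limit point of $T_\Lambda$ as $\Lambda\to\infty$ is thus a spherical Ahlfors current, contrary to the assumption.\\

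Now suppose the derivatives are unbounded on the sets $Z_{-L/4,L/4}$. As the areas on $Z_{s-1,s+1}$ are bounded, rescaling produces a rational curve \cite[Section~4.2]{McD12}. This again yields a spherical Ahlfors current.
\end{proof}

\subsection{Passing to the limit}\label{limit_sec}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{loop_thm}}}}]
Fix $p\in M$. For each integer $L\ge4$, let $u_L$ be an $L$-cylinder as in Corollary~\ref{long_crl}.\\

(a) Extend $e_{u_L}$ by zero to $\R$. By the Hardy-Littlewood inequality, its maximal function exceeds $4C_0$ on a set of measure at most $3L/4$. Hence there is $s_L\in[-L/2,L/2]$ such that the translate $u_L(\cdot+s_L)$ has area at most $8C_0r$ on $Z_{-r,r}$ for all $r\le L/2$. By compactness modulo bubbling and removal of singularities \cite[Sections~4.5 and 4.6]{McD12}, a subsequence of these translates converges to a $J$-holomorphic map $u:Z\lra M$, smoothly on compact subsets of the complement of a closed discrete set. The limit satisfies the same area bounds. Some circle $\{s=\textnormal{const}\}$ misses the discrete set, so $u$ is in the class $\gamma$.\\

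(b) By Corollary~\ref{long_crl}, $d_J(p,u_L(0))=0$. Let $\delta>0$ be the injectivity radius of $M$. The loop $u_L(0,\cdot)$ is not contractible, so $|du_L(it_L)|\ge\delta$ for some $t_L\in[0,1]$. Regard $u_L$ as a map on the strip $\{|s|\le L\}\subset\C$ and define
$$w_L:\D\lra M,\qquad w_L(\zeta):=u_L\big(it_L+\sqrt L\,\zeta\big).$$
Then $|dw_L(0)|\ge\delta\sqrt L\to\infty$. The map $u_L$ is defined on the disk of radius $L$ around $0$, while $w_L$ only uses its values on the concentric disk of radius $\sqrt L+1$. Therefore $d_J(p,w_L(\zeta))\to0$ uniformly in $\zeta$. By Lemmas~\ref{brody_lmm} and \ref{continuity_lmm}, there is a complex line on which $d_J(p,\cdot)$ vanishes.\\

(c) Under the assumption, $J$ has no rational curves, so $u_L(0)=p$. By Proposition~\ref{gradient_prp}, $|du_L|\le K$ on $Z_{-L/4,L/4}$. By elliptic compactness \cite[Theorem~4.1.1]{McD12}, a subsequence converges smoothly on compact sets to a $J$-holomorphic map $u:Z\lra M$. It lies in the class $\gamma$ and satisfies $u(0)=p$ and $|du|\le K$.
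\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{product_thm}}}}]
Part (a) is Theorem~\ref{fibration_thm} for the projection to $T^2$. For the other parts, apply Theorem~\ref{loop_thm} to the loop of translations $\phi_t(x,y):=(x,y+tm)$, with $m\in\Z^2$ nonzero. The form $\omega_X\oplus\omega_{std}$ is aspherical whenever $\omega_X$ is.
\end{proof}

\begin{rmk}
Suppose $\omega_X$ is aspherical and $u:Z\lra X\times T^2$ is one of the cylinders just constructed. The translations fix the $X$ coordinate, so for $\alpha=\omega_X$ we may take $\theta=0$ in (\ref{period_eq}). Thus the integral of $u^*\omega_X$ over $Z_{-r,r}$ is bounded independently of $r$, whereas the area is at least $2\delta^2r$. The Ahlfors currents $T$ obtained as $r\to\infty$ therefore satisfy $T(\omega_X)=0$ and $T(\omega_{std})=1$. The construction in \cite{Cat25} does not give such homological control.
\end{rmk}

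\begin{proof}[{\bf{\emph{Proof of Corollary~\ref{nil_crl}}}}]
Here $G$ is a simply connected nilpotent Lie group and $\Gamma$ is a lattice. The center of $G$ is nontrivial and $\Gamma$ meets it in a lattice \cite[Chapter~II]{Rag72}. Choose a nonzero central element $\xi$ of the Lie algebra with $\exp\xi\in\Gamma$. Then
$$\phi_t(\Gamma g):=\Gamma g\exp(t\xi)=\Gamma\exp(t\xi)g$$
defines a loop of diffeomorphisms of $N$. They are induced by left translations and so preserve $\omega_N$. The orbits represent $\exp\xi\neq1$ in $\pi_1(N)=\Gamma$. Since $G$ is contractible, $\omega_N$ is aspherical. The claims follow from Theorem~\ref{loop_thm}, applied to $\phi_t$ on $N$ and to $\id\times\phi_t$ on $X\times N$.
\end{proof}

\section{Chains of cylinders}\label{chain_sec}

It remains to prove Theorem~\ref{chain_thm}. Any two points of a torus are joined by a broken path consisting of one segment in each coordinate direction. A degree argument shows that this remains true when the segments are replaced by arcs on $J$-holomorphic cylinders.

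\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{chain_thm}}}}]
Let $M:=X\times T^{2n}$ and $k:=2n$, and fix $p\in M$ and $y\in T^{2n}$. Let $m_1,\dots,m_k$ be the standard basis of $\Z^k$. We write the translation action of $T^{2n}$ on $M$ additively. Fix $L\ge4$. For $1\le l\le k$, let $\fM_l:=\fM(\cD_L)$, where $\cD_L$ is the datum associated with the loop $x\mapsto x+tm_l$. The symplectic form on $M$ is aspherical, so Proposition~\ref{existence_prp}(2) applies to each $\fM_l$. Let
$$P:=\fM_1\times\dots\times\fM_k\times(\R/\Z)^k.$$
For $s\in[-\infty,0]$, define $F_s:P\lra(M\times M)^k$ by
$$F_s(v_1,\dots,v_k,t_1,\dots,t_k):=\big(v_l(s,0),\;v_l(s,t_l)+t_lm_l\big)_{l=1}^k.$$
This is a homotopy from $F_0$ to $F_{-\infty}=H\circ(\ev_{-\infty}\times\dots\times\ev_{-\infty}\times\id)$, where
$$H:M^k\times(\R/\Z)^k\lra(M\times M)^k,\qquad H(x_1,\dots,x_k,t_1,\dots,t_k):=(x_l,\,x_l+t_lm_l)_{l=1}^k.$$

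Let $S\subset(M\times M)^k$ be the set of tuples $(p_l,q_l)_{l=1}^k$ with
$$p_1=p,\qquad q_l=p_{l+1}\ \textnormal{ for }l<k,\qquad q_k\in X\times\{y\}.$$
This is a closed orientable submanifold of codimension $k\dim M+k$, which is the dimension of the domain of $H$. The point $H(x,t)$ lies in $S$ if and only if
$$x_1=p,\qquad x_{l+1}=x_l+t_lm_l,\qquad p+\textstyle\sum_lt_lm_l\in X\times\{y\}.$$
This system has exactly one solution, and its linearization has only the zero solution. Thus $H$ meets $S$ transversely at one point and pulls the Poincar\'e dual $\rho$ of $S$ back to a generator of the top cohomology. Consequently, $F_0^*\rho=F_{-\infty}^*\rho$ is, up to sign, the cross product of the classes $\ev_{-\infty}^*\mu\in\check H^*(\fM_l;\Q)$ and the top class of $(\R/\Z)^k$. It is nonzero by Proposition~\ref{existence_prp}(2) and the K\"unneth formula for the \v Cech cohomology of compact spaces. As $\rho$ vanishes on the complement of $S$, the image of $F_0$ meets $S$.\\

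By Lemma~\ref{long_lmm}, a point of $F_0^{-1}(S)$ gives $t_1,\dots,t_k\in\R/\Z$ and $L$-cylinders $u_1,\dots,u_k$ in the classes $m_1,\dots,m_k$ such that
\begin{equation}\label{chain_eq}
u_1(0)=p,\qquad u_l(it_l)=u_{l+1}(0)\ \textnormal{ for }l<k,\qquad u_k(it_k)\in X\times\{y\}.
\end{equation}
By Proposition~\ref{gradient_prp}, their derivatives on $Z_{-L/4,L/4}$ are bounded independently of $L$. Along a subsequence $L\to\infty$, the parameters $t_l$ converge and the maps $u_l$ converge smoothly on compact sets. The limits are $J$-holomorphic maps $Z\lra M$ with bounded derivative in the classes $m_l$, and they still satisfy (\ref{chain_eq}). They lift to the required chain of complex lines. When $X$ is a point, the triangle inequality gives $d_J(p,y)=0$.
\end{proof}

\end{document}
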